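\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}

\title{Automatic structures and discretisable quasi-actions on products}
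\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a group quasi-isometric to a product of non-elementary hyperbolic spaces is biautomatic if and only if it is Helly, if and only if its quasi-action on every factor is discretisable. For two factors, these conditions are also equivalent to automaticity. We prove that no irreducible uniform lattice in the product of a semisimple Lie group and the automorphism group of a tree is automatic. This establishes a conjecture of Hughes--Valiunas in a stronger form, and shows that hierarchically hyperbolic groups need not be automatic. The proofs construct an invariant geodesic current from a finite state automaton.
\end{abstract}
\maketitle

\section{Introduction}
A basic question about any class of non-positively curved groups is which of its members are automatic or biautomatic \cite{ECH,FHT}. We study this question for groups quasi-isometric to products of hyperbolic spaces.

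By a theorem of Kapovich--Kleiner--Leeb \cite{KKL}, such a group $\Gamma$ coarsely permutes the factors, and the stabiliser $\Gamma_i$ of the $i$th factor quasi-acts on that factor. Margolis \cite{Mar} calls a cobounded quasi-action \emph{discretisable} if it is quasi-conjugate to an action on a connected locally finite graph. We show that this is exactly the property which decides biautomaticity.

\begin{thmA}[Section \ref{sec:class}]\label{thm:A}
Let $\Gamma$ be a finitely generated group quasi-isometric to $X_1\times\dots\times X_n$, where the $X_i$ are cocompact proper geodesic non-elementary hyperbolic spaces. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is biautomatic;
\item $\Gamma$ is Helly;
\item the quasi-action of $\Gamma_i$ on $X_i$ is discretisable for every $i$.
\end{enumerate}
If $n=2$, they are also equivalent to:
\begin{enumerate}
\item[(4)] $\Gamma$ is automatic.
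\end{enumerate}
\end{thmA}

Margolis showed that $\Gamma$ acts geometrically on a product of rank one symmetric spaces and locally finite hyperbolic graphs. He deduced that $\Gamma$ is Helly when no $X_i$ is quasi-isometric to a symmetric space \cite[\S6]{Mar}, and his argument gives $(3)\Rightarrow(2)$. The implication $(2)\Rightarrow(1)$ is due to Chalopin--Chepoi--Genevois--Hirai--Osajda \cite{CCGHO}. The new implications are $(1)\Rightarrow(3)$ and $(4)\Rightarrow(3)$.

The closest earlier result is due to Hughes--Valiunas \cite{HV}, who built a non-residually finite lattice in $\PSL_2(\bbR)\times\Aut(T_{24})$ that is not biautomatic. Their example was modelled on the non-biautomatic CAT(0) groups of Leary--Minasyan \cite{LM}, which have a Euclidean factor. Both papers use quasiconvexity of centralisers, a feature of biautomatic structures, and both leave automaticity open.

\subsection*{Irreducible lattices}
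Our methods allow symmetric spaces of any rank as factors.

\begin{thmA}[Section \ref{sec:aut}]\label{thm:B}
Let $G$ be a non-trivial connected semisimple Lie group with trivial centre and no compact factors. Let $T$ be a locally finite leafless tree with infinitely many ends and cocompact automorphism group. If a uniform lattice in $G\times\Aut(T)$ is automatic, then it is virtually a direct product of two infinite groups.
\end{thmA}

Hughes--Valiunas conjectured that irreducible, non-residually finite uniform lattices in $G\times\Aut(T)$ are not biautomatic \cite[Conjecture 1.3]{HV}. Theorem \ref{thm:B} proves this, with no hypothesis on residual finiteness and with automaticity in place of biautomaticity. They also asked whether their own lattice is automatic \cite[Question 1.1]{HV}. It is irreducible and hierarchically hyperbolic, so Theorem \ref{thm:B} gives:

\begin{corA}
There is a hierarchically hyperbolic group that is not automatic.
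\end{corA}

That lattice is asynchronously automatic \cite{HV2}, so Theorem \ref{thm:B} does not extend to asynchronous structures. We can allow any number of factors when one of the actions is faithful.

\begin{thmA}[Section \ref{sec:aut}]\label{thm:D}
Suppose $\Gamma$ acts geometrically on a product of at least two spaces, preserving each factor, where each factor is an irreducible symmetric space of non-compact type or a locally finite non-elementary hyperbolic graph. If the action on one of the symmetric spaces has finite kernel, then $\Gamma$ is not automatic.
\end{thmA}

This applies to irreducible uniform lattices in $\PSL_2(\bbR)\times\PSL_2(\bbR)$. It also applies to the uniform $S$-arithmetic lattices in $\PSL_2(\bbR)\times\PSL_2(\mathbb Q_p)$, whose biautomaticity is singled out as an open problem in \cite[\S1]{HV}. These groups are linear, CAT(0) and quasi-isometric to biautomatic groups; compare \cite[Question 12.4]{LM}.

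\begin{rem*}
We do not know whether (4) can be added to Theorem \ref{thm:A} when $n\geq 3$. We also do not treat Euclidean buildings of higher rank as factors.
\end{rem*}

\subsection*{Currents from automata}
Reading normal forms backwards gives a semiflow on $\Gamma$ whose iterates are uniformly coarse Lipschitz. After passing to a limit, it follows a single strongly connected component of the automaton. A degree argument and a counting argument show that every path in this component has many disjoint fellow travellers. This lets us turn the measure of maximal entropy into a locally finite invariant measure on the space of flats. We then pass to a measure on the flats of one symmetric factor. The Markov property makes this measure an exact product on some rectangle. If $\Gamma$ had dense image in that factor, it would be the Liouville measure, which is nowhere a product.

Several of these steps have precedents. Hughes--Valiunas also use geodesic currents and the density of a projection. Maximal entropy measures on components of an automaton were used for hyperbolic groups by Calegari--Fujiwara \cite{CF}. Taking a supremum of translates to obtain an invariant current follows Furman \cite{Fur}. Lemma \ref{lem:boundary} adapts Kaimanovich's ray criterion \cite{Kai00}. The passage to one factor is a Hopf argument, of the kind applied to leafwise measures by Einsiedler--Katok \cite{EK} and Lindenstrauss \cite{Lin}. No measure classification or arithmeticity theorem is needed.

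\subsection*{Outline}
Section \ref{sec:prelim} contains estimates on flats and defines regular combings. In Section \ref{sec:flows} we state the main technical result, Theorem \ref{thm:main}, and construct the fellow travellers. Section \ref{sec:current} constructs the current and proves Theorem \ref{thm:main}. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:D} are deduced in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}
The letters $c$ and $C$ denote positive constants that may change from line to line. We write $g\mu$ for the pushforward of a measure $\mu$ by $g$, and $\mu\propto\mu'$ if $\mu$ is a positive multiple of $\mu'$. Graphs are connected, and groups act on them by automorphisms.

\subsection{Products of symmetric spaces and hyperbolic graphs}
Let $X=X_1\times\dots\times X_n$, where each $X_i$ is an irreducible symmetric space of non-compact type or a locally finite non-elementary hyperbolic graph. We speak of \emph{symmetric factors} and \emph{graph factors}. For a symmetric factor, let $G_i$ be the identity component of $\Isom(X_i)$.

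A geometric action of $\Gamma$ on $X$ is \emph{standard} if it is a product of actions $\pi_i:\Gamma\to\Isom(X_i)$, and $\pi_i(\Gamma)\leq G_i$ for each symmetric factor. A geometric action preserving the product structure is standard on a finite index subgroup. Fix a standard action and a basepoint $o\in X$ whose coordinates in the graph factors are vertices. We also write $o$ for its projections, and set $|g|=d(o,go)$.

\begin{lem}\label{lem:dense}
\begin{enumerate}
\item If $X_i$ is symmetric, then $\pi_i(\Gamma)$ is Zariski dense in $G_i$, and is either discrete or dense.
\item Let $\Lambda\leq\Gamma$ be commensurated by a finite index subgroup of $\Gamma$. If $X_i$ is symmetric, then $\pi_i(\Lambda)$ is finite or Zariski dense. If $X_i$ is a graph, then $\pi_i(\Lambda)$ has bounded orbits or contains two independent loxodromic elements.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L_i$ be the closure of $\pi_i(\Gamma)$. The image of $\Gamma$ is a uniform lattice in $\prod L_i$, so each $L_i$ is unimodular. If $X_i$ is symmetric, then $G_i/L_i$ has a finite invariant measure, and $L_i$ is Zariski dense by the Borel density theorem. Its Lie algebra is therefore an ideal, which proves (1). If $X_i$ is a graph, unimodularity implies that $L_i$ fixes no point of $\partial X_i$ \cite{CCMT}; see \cite[Lemma 5.2]{Mar}. These conclusions also hold for finite index subgroups of $\Gamma$.

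We prove (2). In a symmetric factor, the Lie algebra of the Zariski closure of $\pi_i(\Lambda)$ is normalised by the commensurator, so it is an ideal. In a graph factor, suppose $\pi_i(\Lambda)$ is unbounded and has no two independent loxodromics. Then some point of $\partial X_i$ has finite $\Lambda$-orbit. There are at most two such points, since a group fixing three boundary points is bounded. The commensurator permutes them, so a finite index subgroup of $\Gamma$ fixes a boundary point. This is a contradiction.
\end{proof}

\subsection{Flats}\label{sec:flats}
If $X_i$ is symmetric, let $r_i$ be its rank, $B_i$ its Furstenberg boundary, and $\cF_i\subseteq B_i\times B_i$ the set of pairs of opposite chambers. Such a pair determines a maximal flat. If $X_i$ is a graph, let $r_i=1$, let $B_i=\partial X_i$, and let $\cF_i$ be the set of pairs of distinct points. Such a pair determines a geodesic line up to uniformly bounded distance.

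Fix a non-empty set $I\subseteq\{1,\dots,n\}$. Let $X_I$, $B$ and $\cF$ be the products over $i\in I$ of the $X_i$, $B_i$ and $\cF_i$, and let $r=\sum_{i\in I}r_i$. A \emph{flat} in $X_I$ is a product of maximal flats and geodesic lines, one in each factor. Let $\cF(D)$ be the set of $\phi\in\cF$ represented by a flat passing within distance $D$ of $o$. These sets are compact, and every compact subset of $\cF$ lies in one of them. Put
\[\Gamma(D)=\{g\in\Gamma\mid d_{X_j}(o,go)\leq D\text{ for all }j\notin I\}.\]
Then $\Gamma(D)^{-1}=\Gamma(D)$ and $\Gamma(D)\Gamma(D')\subseteq\Gamma(D+D')$. The action is geometric and flats are $r$-dimensional, so for all $\phi\in\cF$ and $t\geq1$,
\begin{equation}\label{eq:count}
\#\{g\in\Gamma(D)\mid |g|\leq t,\ g\phi\in\cF(D)\}\leq C_Dt^r.
\end{equation}

\begin{lem}\label{lem:weight}
There are a function $\psi:\Gamma\to(0,1]$ and a non-zero Radon measure $\lambda$ on $\cF$ such that, for all $g,h\in\Gamma$, $D\geq0$ and $t\geq1$:
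\begin{enumerate}
\item $\psi(gh)\geq\psi(g)\psi(h)$ and $\psi(g^{-1})=\psi(g)$;
\item $\sum_{g\in\Gamma(D),\,|g|\leq t}\psi(g)\leq C_Dt^r$;
\item $g\lambda\leq C\lambda$ and $\lambda(\cF(D)\cap g\cF(D))\leq C_D\psi(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
We take $\psi(g)=\prod_{i\in I}\psi_i(go)$ and $\lambda=\prod_{i\in I}\lambda_i$, where $\psi_i$ is a function on $X_i$ with Lipschitz logarithm. It suffices to check (1) and (3) in each factor, and to bound the integral of $\psi_i$ over the ball of radius $t$ by $Ct^{r_i}$.

Suppose $X_i$ is symmetric. Let $\kappa(y)$ be the Weyl chamber valued distance from $o$ to $y$, and let $2\rho$ be the sum of the positive roots with multiplicities. Put $\psi_i(y)=e^{-2\rho(\kappa(y))}$, and let $\lambda_i$ be the $G_i$-invariant measure. Then $\psi_i(go)^{-1}$ is the norm of an exterior power of $\Ad(g)$, and $2\rho$ is invariant under the opposition involution. This gives (1). The volume formula in polar coordinates gives the bound on integrals.

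The same formula shows that $\vol(U)\geq c/\psi_i(go)$, where $U$ is the $1$-neighbourhood of the orbit of $go$ under the stabiliser of $o$. Let $\epsilon=\lambda_i(\cF_i(D)\cap g\cF_i(D))$. For each $y\in U$, the flats in $\cF_i(D)$ passing within $D+1$ of $y$ have measure at least $\epsilon$. On the other hand, the points of $U$ within $D+1$ of a given flat in $\cF_i(D)$ lie in a union of balls of radius $C_D$, one for each element of the Weyl group. Fubini's theorem gives $\epsilon\vol(U)\leq C_D$, proving (3).

Suppose $X_i$ is a graph, with exponential growth rate $\delta$. Put $\psi_i(y)=e^{-\delta d(o,y)}$, so that (1) is clear. We use Coornaert's results \cite{Coo}: there is a quasiconformal measure $\nu$ of dimension $\delta$ on $B_i$, the shadow of a sufficiently large ball about $y$ has measure comparable to $\psi_i(y)$, and spheres of radius $t$ have at most $Ce^{\delta t}$ vertices. These results are stated for proper actions. If Patterson's series is summed over the vertex set instead of an orbit, their proofs use only that the action is cocompact and fixes no boundary point. The measure $\lambda_i=e^{2\delta(a|b)_o}\,d\nu(a)\,d\nu(b)$ is invariant up to a uniform factor. A line passing near $o$ and $go$ has an endpoint in a shadow of $go$, which gives (3).
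\end{proof}

The next lemma says that a Lipschitz perturbation of a flat must return to the flat in many places.

\begin{lem}\label{lem:degree}
For every $K$ there are $D,c>0$ with the following property. Let $F\subseteq X_I$ be a flat, and let $f:F\to X_I$ be a Borel $(K,K)$-coarse Lipschitz map moving each point by at most $b$. If $U\subseteq F$ is a ball whose radius $t$ is large enough in terms of $K$ and $b$, then at least $ct^r$ points of $f(U)$ lie within distance $D$ of $F$.
\end{lem}
\begin{proof}
Write $F=\prod F_i$ and $f=(f_i)$, and let $p_i:X_i\to F_i$ be a nearest point projection.

Suppose $X_i$ is symmetric. We claim that $\|\wedge^{r_i}dp_i\|$ tends to zero as the distance to $F_i$ tends to infinity. The map $p_i$ is $1$-Lipschitz. So if the claim fails, there are $\epsilon>0$ and points $y_k$ with $d(y_k,F_i)\to\infty$ at which all $r_i$ singular values of $dp_i$ are at least $\epsilon$. Translating along $F_i$, we may assume that all $y_k$ have the same projection $y$. Fix a regular unit vector $v\in T_yF_i$, and lift it to a vector of norm at most $1/\epsilon$ at $y_k$. Varying $y_k$ in this direction gives a Jacobi field $J_k$ along $[y,y_k]$ with $J_k(0)=v$. As $F_i$ is totally geodesic, $J_k'(0)$ is normal to $F_i$. Convexity gives $|J_k|\leq1/\epsilon$.

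In the limit we obtain a bounded Jacobi field $J$ along a ray normal to $F_i$. The function $|J|^2$ is convex and has zero derivative at $0$, so it is constant. Hence the plane spanned by $v$ and the direction of the ray has zero curvature. Since $v$ is regular, the ray is tangent to $F_i$. This contradiction proves the claim.

We now define a Lipschitz map $u=(u_i):F\to F$. For a symmetric factor, replace $f_i$ by a Lipschitz map at bounded distance, by geodesic coning over a periodic triangulation of $F$, and compose with $p_i$. For a graph factor, let $u_i$ be the convolution of $p_if_i:F\to F_i\cong\bbR$ with a smooth bump function of radius $R\geq1$. The Lipschitz constant of $u$ is bounded in terms of $K$ alone.

In a graph factor, if $f_i(x)$ is far from $F_i$ compared with $KR$, then hyperbolicity bounds the oscillation of $p_if_i$ on the $R$-ball about $x$ by a uniform constant. Thus $|\nabla u_i(x)|\leq C/R$. Choose first $R$ and then $D$ large. By this estimate and the claim, the Jacobian of $u$ has absolute value at most $1/4$ almost everywhere outside $E=\{x\mid d(f(x),F)\leq D\}$.

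The map $u$ moves points by at most some $b'=b'(K,b)$. By degree theory, $u(U)$ contains a ball of radius $t-b'$. Hence $\vol u(U\cap E)\geq\frac12\vol U$ for large $t$. The distance between $u$ and $(p_if_i)_i$ is bounded in terms of $K$, so $\vol u(U\cap E)\leq C\,\#f(U\cap E)$.
\end{proof}

\subsection{Regular combings}
We refer to \cite{ECH} for automatic and biautomatic groups. Both properties pass to finite index subgroups. We write $\bar w$ for the element represented by a word $w$. The following definition lets us treat the two properties together.

\begin{defn}
Let $H\leq\Gamma$ be infinite. Let $\cL$ be a regular language over a finite generating set of $\Gamma$ that maps bijectively onto $H$, and let $\mathcal T$ be a set of representatives for $\Gamma/H$. Each $g\in\Gamma$ is uniquely $t_g\bar w_g$ with $t_g\in\mathcal T$ and $w_g\in\cL$. Let $P_k(g)=t_g\bar w$, where $w$ is obtained from $w_g$ by deleting its last $k$ letters, or all its letters if there are fewer. We call $(\cL,\mathcal T)$ a \emph{regular combing along $H$} if the maps $P_k:\Gamma\to\Gamma$ are coarse Lipschitz with constants independent of $k$.
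\end{defn}

\begin{lem}\label{lem:combing}
\begin{enumerate}
\item An infinite automatic group has a regular combing along itself.
\item Let $\Gamma$ be biautomatic, and let $H$ be the centraliser of a finite subset. Suppose $H$ is infinite and $\mathcal T$ can be chosen so that $g\mapsto t_g$ is coarse Lipschitz. Then $\Gamma$ has a regular combing along $H$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a structure with unique representatives \cite[Theorem 2.5.1]{ECH}. In case (2), keep only the words representing elements of $H$. They form a regular language by \cite[Proposition 4.3]{GS}. If $g$ and $g'$ are adjacent, the paths from $t_g$ to $g$ and from $t_{g'}$ to $g'$ are uniformly close at both ends. They therefore fellow travel, and their lengths differ by a bounded amount \cite[Lemma 2.3.9]{ECH}; see also \cite[\S2.2]{HV}. So they still fellow travel when parametrised from their terminal points.
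\end{proof}

\section{Flows and fellow travellers}\label{sec:flows}
This section and the next prove the following theorem, whose hypotheses we assume throughout.

\begin{thm}\label{thm:main}
Suppose $\Gamma$ has a standard action on $X$ and a regular combing along $H$. Then there is an infinite subgroup $\Lambda$, conjugate into $H$, such that for every symmetric factor $X_i$, either $\pi_i(\Lambda)$ is finite or $\pi_i(\Gamma)$ is discrete.
\end{thm}

\subsection{A flow in one component}\label{sec:component}
Let $\cA$ be a deterministic automaton accepting $\cL$, with state set $Q$ and initial state $q_0$, in which every state lies on an accepting path. Let $\tilde\cA$ be the directed graph with vertex set $\Gamma\times Q$ and an edge from $(g,p)$ to $(g\bar e,p')$ for each edge $e$ from $p$ to $p'$. We put $d((g,p),(g',p'))=|g^{-1}g'|$. Uniqueness of representatives gives:
\begin{itemize}
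\item[(U)] A path in $\cA$ is determined by its initial state, its terminal state and the element it represents.
\end{itemize}

\begin{defn}
A \emph{$K$-flow} is a subgraph $\omega\subseteq\tilde\cA$, not necessarily connected, with two properties. First, each vertex $z$ of $\omega$ has exactly one incoming edge in $\omega$; we denote its initial vertex by $Pz$. Second, $d(P^kz,P^kz')\leq Kd(z,z')+K$ for all vertices $z,z'$ of $\omega$ and all $k\geq0$.
\end{defn}

\begin{prop}\label{prop:flow}
There are a strongly connected component $\cC$ of $\cA$, a state $q\in\cC$, a finite set $\Theta\subseteq\Gamma$ and a flow $\omega$ lying over $\cC$, such that for every $g\in\Gamma$ there is an $f\in\Theta$ with $(gf,q)\in\omega$.
\end{prop}
\begin{proof}
Let $\omega_0$ be the union of all paths in $\tilde\cA$ starting in $\mathcal T\times\{q_0\}$. Any such path can be completed to an accepting path by at most $|Q|$ edges, chosen in terms of its last state. It follows that each vertex of $\omega_0$ is reached by exactly one such path. It also follows that, for some $K$, the inequality defining a $K$-flow holds whenever $P^kz$ and $P^kz'$ exist.

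Let $h_j\to\infty$ in $H$. The distance from $h_j$ to $\mathcal T$ tends to infinity, because the maps $P_k$ are uniformly coarse Lipschitz and fix $\mathcal T$. So a subsequence of $h_j^{-1}\omega_0$ converges, in the product topology on subgraphs, to a $K$-flow whose vertex set projects onto $\Gamma$. Such flows therefore form a non-empty compact $\Gamma$-space. Let $\Omega$ be a minimal non-empty closed invariant subset.

For a vertex $z$, let $\Omega_z\subseteq\Omega$ consist of the flows that contain $z$ and in which the backward ray from $z$ lies over a single strongly connected component. These sets are closed. They cover $\Omega$, since a ray changes component only finitely often. By Baire's theorem and invariance, some $\Omega_{(1,q)}$ has non-empty interior. Minimality and compactness give a finite set $\Theta$ with $\Omega=\bigcup_{f\in\Theta}\Omega_{(f,q)}$.

Let $\cC$ be the component of $q$. Take any $\omega_1\in\Omega$, and let $\omega$ be the union of its backward rays that lie over $\cC$. For each $g$ we have $g^{-1}\omega_1\in\Omega_{(f,q)}$ for some $f\in\Theta$, and so $(gf,q)\in\omega$.
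\end{proof}

From now on, a \emph{path} is a path in $\cC$ and a \emph{loop} is a path from $q$ to $q$. Let $V$ be the monoid of elements represented by loops, and put $\Lambda=\langle V\rangle$. It is infinite by (U). If $a$ is a path in $\cA$ from $q_0$ to $q$, then $\bar aV\bar a^{-1}\subseteq H$, so $\Lambda$ is conjugate into $H$.

It is convenient to normalise the labels. Choose a path $a_p$ from $q$ to each state $p\in\cC$, with $a_q$ trivial. Replace the label $\bar e$ of an edge from $p$ to $p'$ by $\bar a_p\bar e\bar a_{p'}^{-1}$, and rename the vertex $(g,p)$ as $(g\bar a_p^{-1},p)$. This preserves $V$, property (U) and the conclusion of Proposition \ref{prop:flow}. Now each $a_p$ represents the identity. It follows that all edge labels lie in $\Lambda$, and they generate it.

Let $I$ be the set of $i$ such that $\Lambda$ has unbounded orbits in $X_i$. It is non-empty, and $\Lambda\subseteq\Gamma(D_0)$ for some $D_0$. We use the notation of Section \ref{sec:flats} for this set $I$.

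\subsection{Crowded paths}
Given constants $c_1,D_1,K_1>0$ and $s\geq1$, we call a path \emph{$s$-crowded} if it has a lift $(g_l,p_l)_{l=0}^k$ to $\omega$ with the following property. There are at least $c_1s^r$ paths $(g_l^j,p_l^j)_{l=0}^k$ in $\omega$ such that, for each $l$, the vertices $(g^j_l,p^j_l)$ are distinct and
\[g_l^{-1}g_l^j\in\Gamma(D_1),\qquad |g_l^{-1}g_l^j|\leq K_1s.\]
Subpaths of $s$-crowded paths are $s$-crowded.

\begin{prop}\label{prop:crowded}
The constants $c_1,D_1,K_1$ can be chosen so that every path is $s$-crowded for every $s\geq1$. In particular, every path lifts to $\omega$.
\end{prop}

We prove this by comparing two estimates.

\begin{lem}\label{lem:upper}
We have $\sum_{|w|=k}\psi(\bar w)\leq C$ for all $k$, where the sum is over paths of length $k$.
\end{lem}
\begin{proof}
Let $Z_k$ be the corresponding sum over loops. By (U) and Lemma \ref{lem:weight}, we have $Z_k^j\leq Z_{jk}\leq C(jk)^r$ for all $j,k\geq1$. Thus $Z_k\leq1$. Every path can be completed to a loop by adding at most $|Q|$ edges at each end, and the lemma follows.
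\end{proof}

\begin{lem}\label{lem:lower}
For suitable $c_1,D_1,K_1$ there is a $c>0$ such that, for all $s,k\geq1$, the set $\cW_{s,k}$ of $s$-crowded paths of length $k$ satisfies $\sum_{w\in\cW_{s,k}}\psi(\bar w)\geq c$.
\end{lem}
\begin{proof}
All constants in this proof are independent of $s$ and $k$. Let $F\subseteq X_I$ be a flat representing $\phi\in\cF$, and regard it as a subset of $X_I\times\{o\}\subseteq X$. For $x\in F$, make a Borel choice of a vertex $z(x)=(g,p)$ of $\omega$ with $go$ uniformly close to $x$. Let $f(x)$ be the projection to $X_I$ of the orbit point of $P^kz(x)$. Then $f$ is coarse Lipschitz uniformly in $k$, and moves points by at most $Ck$.

Let $t$ be large in terms of $s$ and $k$. Apply Lemma \ref{lem:degree} to the ball of radius $t$ in $F$ centred at a point nearest to $o$. We obtain a set $Z$ of at least $ct^r$ vertices $z(x)$, with $x$ in this ball, on which $P^k$ is injective. Moreover, there is a constant $D$ such that $g\in\Gamma(D)$ and $g^{-1}\phi\in\cF(D)$ for all $(g,p)\in Z\cup P^kZ$. Enlarge $D$ so that $\lambda(\cF(D))>0$.

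Tile $F$ by cubes of side $s$, and partition $Z$ accordingly. There are at most $C(t/s)^r$ parts. So if $c_1$ is small, at least half of $Z$ lies in parts with at least $c_1s^r$ elements. Consider the backward paths of length $k$ from the vertices of one such part. They are distinct at all times, as $P^k$ is injective on $Z$. They stay within $Cs$ of one another, and they lie in $\Gamma(D+D_0)$. Hence they are all $s$-crowded for suitable $D_1$ and $K_1$.

If such a path $w$ ends at $(g,p)$, then it starts at $g\bar w^{-1}$. Hence $g^{-1}\phi$ lies in
\[U=\bigcup_{w\in\cW_{s,k}}\cF(D)\cap\bar w^{-1}\cF(D).\]
Let $S=\{g\in\Gamma(D)\mid|g|\leq2t\}$. We have shown that each $\phi\in\cF(D)$ lies in $gU$ for at least $ct^r$ elements $g\in S$. By Lemma \ref{lem:weight} and \eqref{eq:count},
\begin{align*}
ct^r\lambda(\cF(D))&\leq\sum_{g\in S}\lambda(\cF(D)\cap gU)\leq C\sum_{g\in S}\lambda(g^{-1}\cF(D)\cap U)\\
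&\leq Ct^r\lambda(U)\leq Ct^r\sum_{w\in\cW_{s,k}}\psi(\bar w).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crowded}]
Suppose a path $y$ is not $s$-crowded. We may assume it has positive length. No $s$-crowded path contains $y$. For $0<a<k$, $w\in\cW_{s,a}$ and $w'\in\cW_{s,k-a}$, form a path $wuyu'w'$ with $|u|,|u'|\leq|Q|$. The first occurrence of $y$ in this path ends between positions $a+1$ and $a+|Q|+|y|$. Hence each path arises from boundedly many triples $(a,w,w')$.

By Lemma \ref{lem:lower} and supermultiplicativity, the sum of $\psi$ over the resulting paths is at least $c(k-1)$, where $c>0$ depends on $y$ but not on $k$. Their lengths take at most $2|Q|+1$ values. For large $k$ this contradicts Lemma \ref{lem:upper}.
\end{proof}

\section{The current associated to a flow}\label{sec:current}
In this section we study random paths in $\cC$ and complete the proof of Theorem \ref{thm:main}.

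\subsection{Random paths and their companions}
Let $\Sigma$ be the space of bi-infinite edge paths $x=(x_l)_{l\in\mathbb Z}$ in $\cC$, with shift $\sigma$. Define $g_l(x)\in\Lambda$ by $g_0=1$ and $g_l=g_{l-1}\bar x_l$. Let $p(x)$ be the terminal state of $x_0$. We call $(x_l)_{l\leq0}$ the \emph{past} of $x$ and $(x_l)_{l>0}$ its \emph{future}.

By Parry's theorem \cite{Par}, $\sigma$ has a unique measure of maximal entropy $\bbP$. It is an ergodic Markov measure that gives every path positive probability. In particular, the past and future are independent given $p(x)$. We \emph{resample the past} of $x$ by keeping its future and drawing a new past, independently given $p(x)$. The result again has law $\bbP$. Resampling the future is defined in the same way.

\begin{lem}\label{lem:constant}
Let $S$ be a standard Borel $\Lambda$-space, and let $u:\Sigma\to S$ be measurable with $u(x)=\bar x_1u(\sigma x)$ almost surely. Suppose either that $u$ is almost surely unchanged by each kind of resampling, or that $S$ is finite. Then $u$ is almost surely constant, and its value is fixed by $\Lambda$.
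\end{lem}
\begin{proof}
In the first case, $u$ is a function of the state, and $u(p)=\bar e\,u(p')$ for every edge $e$ from $p$ to $p'$. The paths $a_p$ show that $u$ is constant. Its value is then fixed by all edge labels.

Suppose $S$ is finite, and let $x'$ be obtained by resampling the past of $x$. Then $u(x)\neq u(x')$ if and only if $u(\sigma^lx)\neq u(\sigma^lx')$. The paths $\sigma^lx$ and $\sigma^lx'$ have law $\bbP$ and agree in all coordinates greater than $-l$. Approximating $u$ by functions of finitely many coordinates and letting $l\to\infty$, we see that this event has probability zero. The same argument applies to the future, so we are in the first case.
\end{proof}

A pair $(\delta,x')\in\Gamma\times\Sigma$ is a \emph{companion} of $x$ if the \emph{differences} $\delta_l=g_l(x)^{-1}\delta g_l(x')$ take finitely many values. The shift acts on such triples by $(x,\delta,x')\mapsto(\sigma x,\delta_1,\sigma x')$.

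\begin{lem}\label{lem:coupling}
Let $\Sigma'$ be a closed shift-invariant set of tuples $(x,(\delta^j,x^j)_{j=1}^N)$, where each $(\delta^j,x^j)$ is a companion of $x$ with differences in a fixed finite set. If $\Sigma'$ projects onto $\Sigma$, then it carries a probability measure under which $x$ and every $x^j$ have law $\bbP$.
\end{lem}
\begin{proof}
As $\Sigma'$ is compact, $\bbP$ lifts to a shift-invariant measure on $\Sigma'$. By (U), the path $x_1\dots x_k$ is determined by its two end states, by $\delta^j_0$ and $\delta^j_k$, and by $x^j_1\dots x^j_k$. Hence the law of $x^j$ has entropy at least that of $\bbP$, and so equals $\bbP$.
\end{proof}

We call $\delta\in\Gamma$ \emph{admissible} if there are random paths $x$ and $x'$, each with law $\bbP$, such that $(\delta,x')$ is a companion of $x$ with positive probability.

\begin{lem}\label{lem:admissible}
The subgroup generated by $\Lambda$ and the admissible elements has finite index in $\Gamma$ and commensurates $\Lambda$.
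\end{lem}
\begin{proof}
Fix $g\in\Gamma$. By Proposition \ref{prop:crowded}, any path ending at $q$ has a lift to $\omega$, say ending at $(h,q)$. There is an $f\in\Theta$ with $(hgf,q)\in\omega$. The backward path from this vertex fellow travels the lift. The differences lie in $\Lambda g\Theta\Lambda$ and are bounded in terms of $g$. By compactness, every $x\in\Sigma$ has a companion with differences in a fixed finite subset of $\Lambda g\Theta\Lambda$. Lemma \ref{lem:coupling} now shows that $\Lambda g\Theta\Lambda$ contains an admissible element. So the subgroup in the statement meets $g\Theta$ for every $g$, and has finite index.

Let $\delta$ be admissible. Then $(\delta,x')$ is a companion of $x$ for some $x,x'$ that each contain every finite path. The cosets $g_l(x)^{-1}\delta\Lambda=\delta_l\Lambda$ form a finite subset $S=\{y_1,\dots,y_k\}$ of the $\Lambda$-orbit of $\delta\Lambda\in\Gamma/\Lambda$.

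Suppose this orbit is infinite. A finite set preserved by $V^{-1}$ is preserved by $\Lambda$, so $V^{-1}y$ is infinite for every $y$ in the orbit. We can therefore choose loops $v_1,\dots,v_k$ inductively so that $(\bar v_1\cdots\bar v_j)^{-1}y_j\notin S$ for each $j$. But then $v_1\cdots v_k$ cannot occur in $x$, a contradiction. Thus $\Lambda\cap\delta\Lambda\delta^{-1}$ has finite index in $\Lambda$. Interchanging $x$ and $x'$ gives the same conclusion for $\delta^{-1}$.
\end{proof}

\subsection{The flat of a random path}
\begin{lem}\label{lem:boundary}
There is a Borel map $\zeta=(b^-,b^+):\Sigma\to\cF$ with the following properties on a shift-invariant conull set.
\begin{enumerate}
\item The point $b^-(x)$ depends only on the past of $x$, and $b^+(x)$ only on its future.
\item If $(\delta,x')$ is a companion of $x$, then $\zeta(x)=\delta\zeta(x')$. In particular, $\zeta(x)=\bar x_1\zeta(\sigma x)$.
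\item The map $x\mapsto(\zeta(x),p(x))$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
The excursions of $x$ between successive visits to $q$ are independent and identically distributed. Their lengths have an exponential moment, and their possible values generate $V$. For $i\in I$, Lemmas \ref{lem:dense} and \ref{lem:admissible} show that $\pi_i(\Lambda)$ is Zariski dense or contains two independent loxodromics.

We use the following facts about such random walks. Almost surely, the orbit of the walk in $X_i$ stays within sublinear distance of a geodesic ray of deterministic positive speed. In a symmetric factor, the ray has a deterministic regular type, and its endpoint chamber is almost surely opposite to any given chamber \cite{GR,GM,Kai89}; see also \cite{BQ}. In a graph factor, the law of its endpoint has no atoms \cite{MT}.

By the law of large numbers, the same statements hold for the sequences $g_k(x)o$ and $g_{-k}(x)o$ as $k\to\infty$. Let $b^+(x),b^-(x)\in B$ be their endpoints. These are independent given $p(x)$, so $\zeta(x)\in\cF$ almost surely. Properties (1) and (2) are immediate.

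We prove (3). Write $\Ent$ for Shannon entropy. Once $x_1,\dots,x_l$ are known, the points $b^+(x)$ and $b^+(\sigma^lx)$ determine each other. The chain rule and the Markov property therefore give
\[\Ent(x_1,\dots,x_k\mid b^+,p)=k\Ent(x_1\mid b^+,p).\]
Let $\epsilon>0$. With probability tending to one as $k\to\infty$, the point $g_k(x)o$ lies within $\epsilon k$ of a point determined by $b^+(x)$ and $k$. By (U), this leaves at most $Ce^{C\epsilon k}$ possibilities for $x_1\dots x_k$. So the left side is $o(k)$, and $\Ent(x_1\mid b^+,p)=0$. Hence $(b^+,p)$ determines the future almost surely. In the same way, $(b^-,p)$ determines the past.
\end{proof}

\subsection{An invariant current}
Let $\mu=\zeta_*\bbP$, and let
\[m=\sup_{g\in\Lambda}g\mu\]
be the least measure on $\cF$ dominating all these translates. It is $\Lambda$-invariant, and a set is $m$-null exactly when all its $\Lambda$-translates are $\mu$-null. We say that a measure on a square $S\times S$ is \emph{somewhere a product} if its restriction to some Borel set is a product of two non-zero finite measures on $S$.

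\begin{prop}\label{prop:current}
\begin{enumerate}
\item The measure $m$ is finite on compact subsets of $\cF$.
\item The group $\Gamma'=\{g\in\Gamma\mid gm\propto m\}$ has finite index in $\Gamma$. Moreover, $gm\leq C_Dm$ for all $g\in\Gamma'\cap\Gamma(D)$.
\item As a measure on $B\times B$, $m$ is somewhere a product.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Fix $s\geq1$. By Proposition \ref{prop:crowded} and compactness, each $x\in\Sigma$ has $N=\lceil c_1s^r\rceil$ companions $(\delta^j,x^j)$ satisfying the distinctness and distance conditions in the definition of crowded paths. Apply Lemma \ref{lem:coupling} to the set of all such tuples. Each $\zeta(x^j)=(\delta^j)^{-1}\zeta(x)$ has law $\mu$, and each element of $\Gamma$ occurs at most $|Q|$ times among the $\delta^j$. Summing over $j$ gives
\begin{equation}\label{eq:key}
\mu\leq Cs^{-r}\sum_{h\in\Gamma(D_1),\ |h|\leq K_1s}h\mu,
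\end{equation}
with $C$ independent of $s$.

Let $S\subseteq\Gamma(D)$ be finite, and take $s\geq1$ with $s\geq|g|$ for all $g\in S$. By \eqref{eq:key},
\[\sup_{g\in S}g\mu\leq Cs^{-r}\sum_{h\in\Gamma(D+D_1),\ |h|\leq(K_1+1)s}h\mu.\]
By \eqref{eq:count}, the right side gives $\cF(R)$ a mass bounded in terms of $D$ and $R$ alone. Therefore $m^D=\sup_{g\in\Gamma(D)}g\mu$ is finite on compact sets. Finally, $m\leq m^{D_0}$.

(2) We first show that $m$ is ergodic for every finite index subgroup $\Lambda_1\leq\Lambda$. Let $A\subseteq\cF$ be $\Lambda_1$-invariant. Apply Lemma \ref{lem:constant} to the map sending $x$ to $\{g\Lambda_1\in\Lambda/\Lambda_1\mid\zeta(x)\in gA\}$. It shows that the $\Lambda$-translates of $A$ are all $\mu$-null or all $\mu$-conull, as required.

Let $\delta$ be admissible. By Lemma \ref{lem:boundary}(2), the measures $\mu$ and $\delta\mu$ are not mutually singular, and so neither are $m$ and $\delta m$. By Lemma \ref{lem:admissible} and the previous paragraph, both $m$ and $\delta m$ are invariant and ergodic under $\Lambda\cap\delta\Lambda\delta^{-1}$. Thus $\delta\in\Gamma'$, and $\Gamma'$ has finite index by Lemma \ref{lem:admissible}. For $g\in\Gamma'\cap\Gamma(D)$ we have $gm\leq m^{D+D_0}$, which bounds the constant of proportionality.

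(3) Let $\hat m$ be the product of $m$ with counting measure on $Q$. By Lemma \ref{lem:boundary}(3), the map $(\zeta,p)$ identifies $(\Sigma,\bbP)$ with a Borel subset of $\cF\times Q$, carrying a measure $\varrho\hat m$ with $\varrho\leq1$. The shift becomes a bijection of this subset, given piecewise by $(\phi,p)\mapsto(\bar e^{-1}\phi,p')$. It therefore preserves $\hat m$ as well as $\varrho\hat m$. By ergodicity of $\bbP$, the density $\varrho$ is constant where it is positive.

Hence the law of $\zeta$, conditioned on $p(x)=q$, is proportional to $m|_E$ for some Borel set $E$. This law is a product, by the Markov property and Lemma \ref{lem:boundary}(1).
\end{proof}

\subsection{Passing to one factor}
\begin{prop}\label{prop:factor}
For each $i\in I$ there is a Radon measure $\nu$ on $\cF_i$ that is somewhere a product and satisfies $g\nu\propto\nu$ for all $g\in\Gamma'$.
\end{prop}
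\begin{proof}
If $I=\{i\}$, take $\nu=m$. Otherwise put $J=I\setminus\{i\}$ and write $\cF=\cF_i\times\cF_J$. Let $\theta$ be a probability measure in the class of the projection of $m$ to $\cF_J$, and disintegrate $m=\int m_\eta\,d\theta(\eta)$. For $\eta$ in a $\Gamma'$-invariant conull set, $m_\eta$ is a non-zero Radon measure on $\cF_i$ and
\begin{equation}\label{eq:equiv}
gm_\eta\propto m_{g\eta}\qquad\text{for all }g\in\Gamma'.
\end{equation}
Let $\eta(x)$ be the $\cF_J$-coordinate of $\zeta(x)$. We claim that the projective class of $m_{\eta(x)}$ is almost surely unchanged by resampling. By symmetry, it suffices to treat $x'$ obtained by resampling the past of $x$. Put $\eta=\eta(x)$ and $\eta'=\eta(x')$.

For $b\in B$ and $t\in\mathbb N$, let $y_t(b)\in X$ be obtained from $o$ by moving a distance $t$ towards $b_j$ in each factor $j\in J$, leaving the other coordinates fixed. In a symmetric factor we move in the direction in the chamber $b_j$ dual to the sum of the positive roots. This direction is regular and is fixed by the opposition involution. Make a Borel choice of $\gamma_t(b)\in\Gamma'$ with $d(\gamma_t(b)y_t(b),o)\leq D$, for a fixed $D$. Then $\gamma_t(b)\in\Gamma(D)$, and $\pi_i(\gamma_t(b))$ lies in a fixed compact set.

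Fix $R$. For $\phi=(a,b)\in\cF(R)$, the projections of the points $y_t(b)$ to $X_I$ stay uniformly close to the flat of $\phi$. So there is an $R'$, independent of $t$ and $\phi$, such that $\gamma=\gamma_t(b)$ satisfies
\[\gamma\phi\in\cF(R'),\qquad d(\gamma o,y_t(\gamma a))\leq R'.\]
The second inequality shows that $\gamma\phi$ determines $\gamma$ up to boundedly many choices. Thus the map $\Phi_t:\cF(R)\to\cF(R')$, $\phi\mapsto\gamma\phi$, has bounded multiplicity. By Proposition \ref{prop:current}(2) and the inequality $\mu\leq m$,
\begin{equation}\label{eq:transport}
(\Phi_t)_*\bigl(\mu|_{\cF(R)}\bigr)\leq C_R\,m\qquad\text{for all }t.
\end{equation}

Moreover, if $\phi,\phi'\in\cF(R)$ have the same forward endpoint $b$, then the $\cF_J$-coordinates of $\Phi_t\phi$ and $\Phi_t\phi'$ are asymptotic as $t\to\infty$. In a graph factor, this holds because the Gromov product of the translated backward endpoints tends to infinity. In a symmetric factor, the two flats differ by an element of the unipotent radical of the stabiliser of $b_j$. The conjugates of this element by $\gamma_t(b)$ tend to the identity.

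Let $\epsilon>0$. Lusin's theorem gives a compact set $L\subseteq\cF_J$, inside our conull set, on which the disintegration is vaguely continuous, and such that $m(\cF(R')\setminus(\cF_i\times L))<\epsilon$. We work on the event $\zeta(x),\zeta(x')\in\cF(R)$, and write $\gamma_t=\gamma_t(b^+(x))$. By \eqref{eq:transport}, for each $t$, the part of this event on which $\gamma_t\eta\notin L$ or $\gamma_t\eta'\notin L$ has probability at most $2C_R\epsilon$. By Fatou's lemma, outside a set of probability at most $2C_R\epsilon$, both points lie in $L$ for infinitely many $t$.

Along a subsequence of these times, $\gamma_t\eta$ and $\gamma_t\eta'$ converge to the same point $\eta_\infty\in L$, and $\pi_i(\gamma_t)$ converges to an isometry $h$. Passing to the limit in \eqref{eq:equiv} gives
\[hm_\eta\propto m_{\eta_\infty}\propto hm_{\eta'}.\]
Letting $\epsilon\to0$ and then $R\to\infty$ proves the claim.

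By Lemma \ref{lem:constant}, there is a Radon measure $\nu$, whose projective class is fixed by $\Lambda$, such that $m_{\eta(x)}\propto\nu$ almost surely. The set of $\eta$ with $m_\eta\propto\nu$ is $\Lambda$-invariant, so it is $\theta$-conull by the definition of $m$. Now \eqref{eq:equiv} gives $g\nu\propto\nu$ for all $g\in\Gamma'$.

Finally, choose $E$ such that $m|_E$ is a product of measures on $B\times B$. The conditional measures of $m|_E$ over $\cF_J$ are products of measures on $B_i\times B_i$. They are also proportional to restrictions of $\nu$. So $\nu$ is somewhere a product.
\end{proof}

\begin{lem}\label{lem:liouville}
If $X_i$ is symmetric, then a $G_i$-invariant Radon measure on $\cF_i$ is not somewhere a product.
\end{lem}
\begin{proof}
Use the inner product on the Lie algebra of $G_i$ determined by $o$. For $a\in B_i$, let $\mathfrak n_a$ be the Lie algebra of the unipotent radical of its stabiliser. Let $\Delta(a,b)$ be the absolute determinant, in orthonormal bases, of the Killing pairing between $\mathfrak n_a$ and $\mathfrak n_b$. The function $\Delta^2$ is real analytic on $B_i\times B_i$, and is non-zero exactly on $\cF_i$. Since $\mathfrak n_a$ is the cotangent space of $B_i$ at $a$, the invariant measure is proportional to $\Delta(a,b)^{-1}\,da\,db$. Here $da$ is the smooth measure invariant under the stabiliser of $o$.

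Suppose its restriction to a Borel set is a product. The two factors have densities $f$ and $f'$, and $\Delta(a,b)f(a)f'(b)=1$ almost everywhere on $\{f>0\}\times\{f'>0\}$. So the identity
\[\Delta(a,b)^2\Delta(a',b')^2=\Delta(a,b')^2\Delta(a',b)^2\]
holds on a subset of positive measure in the connected manifold $B_i^4$, and hence everywhere. But it fails when $b=a$, $b'=a'$, and $a$ is opposite to $a'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda$ be as in Section \ref{sec:component}. Suppose $X_i$ is symmetric and $\pi_i(\Lambda)$ is infinite. By Lemmas \ref{lem:dense} and \ref{lem:admissible}, $\pi_i(\Lambda)$ is Zariski dense, so $i\in I$. Let $\nu$ be given by Proposition \ref{prop:factor}.

If $\pi_i(\Gamma)$ is not discrete, then $\pi_i(\Gamma')$ is dense in $G_i$ by Lemma \ref{lem:dense}. The subgroup $\{g\in G_i\mid g\nu\propto\nu\}$ is closed, so it is all of $G_i$. As $G_i$ has no non-trivial homomorphism to $\bbR$, the measure $\nu$ is $G_i$-invariant. This contradicts Lemma \ref{lem:liouville}.
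\end{proof}

\section{Automatic and biautomatic groups acting on products}\label{sec:app}
To apply Theorem \ref{thm:main}, we must deal with the possibility that $\Lambda$ has finite image in a symmetric factor. Throughout Sections \ref{sec:biaut} and \ref{sec:aut}, the group $\Gamma$ has a standard action on $X$.

\subsection{Biautomatic groups}\label{sec:biaut}
\begin{lem}\label{lem:centraliser}
Write $X=X'\times X''$ as a product of two subproducts. Suppose $N\vartriangleleft\Gamma$ has bounded orbits in $X'$ and unbounded orbits in each factor of $X''$. Let $H$ be the centraliser in $\Gamma$ of a sufficiently large finite subset of $N$. Then $Ho$ is at finite Hausdorff distance from $X'\times\{o\}$.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:dense} to $N$. In a symmetric factor of $X''$, the image of $N$ is Zariski dense, so some finite subset of it has trivial centraliser. In a graph factor of $X''$, it contains two independent loxodromics. Their common centraliser fixes four boundary points and so has bounded orbits. Thus $H$ has bounded orbits in $X''$.

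Let $S_D$ be the set of $g\in\Gamma$ moving $o$ by at most $D$ in $X''$. For each $u\in N$, the elements $g^{-1}ug$ with $g\in S_D$ move $o$ by a bounded amount in $X$, so there are finitely many of them. Hence $S_D$ lies in finitely many cosets $Hg$. For large $D$, the set $S_Do$ is coarsely dense in $X'\times\{o\}$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:biaut}
If $\Gamma$ is biautomatic, then $\pi_i(\Gamma)$ is discrete for every symmetric factor $X_i$.
\end{thm}
\begin{proof}
Let $N=\ker\pi_i$, and let $X'$ be the product of the factors in which $N$ has bounded orbits. Let $H$ be given by Lemma \ref{lem:centraliser}. It is infinite, since $X_i$ is a factor of $X'$. The group $H\cap N$ has bounded orbits in $X$, so it is finite.

For $g\in\Gamma$, the set $gHo$ is at uniformly bounded Hausdorff distance from the copy of $X'$ through $go$. So we can choose representatives $t_g\in gH$ that move $o$ by a uniformly bounded amount in $X'$. The $X''$-coordinates of $t_go$ and $go$ are then uniformly close, so $g\mapsto t_g$ is coarse Lipschitz. By Lemma \ref{lem:combing}, $\Gamma$ has a regular combing along $H$.

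The subgroup $\Lambda$ given by Theorem \ref{thm:main} is infinite and conjugate into $H$. Therefore $\pi_i(\Lambda)$ is infinite, and $\pi_i(\Gamma)$ is discrete.
\end{proof}

\subsection{Automatic groups}\label{sec:aut}
\begin{proof}[Proof of Theorem \ref{thm:D}]
Pass to a finite index subgroup whose action is standard. Suppose $\Gamma$ is automatic and $\ker\pi_i$ is finite for a symmetric factor $X_i$. By Lemma \ref{lem:combing} and Theorem \ref{thm:main}, $\pi_i(\Gamma)$ is discrete. So $\Gamma$ acts properly on $X_i$. This is impossible, as it acts cocompactly on the product of $X_i$ with an unbounded space.
\end{proof}

\begin{prop}\label{prop:onegraph}
Suppose $\Gamma$ is automatic, $n\geq2$, and $X$ has exactly one graph factor $Y$. Then there is a non-trivial product $X'$ of symmetric factors such that $\Gamma$ has discrete image in $\Isom(X')$.
\end{prop}
\begin{proof}
Apply Sections \ref{sec:flows} and \ref{sec:current} to an automatic structure with unique representatives. If $\Lambda$ has infinite image in some symmetric factor, we are done by the proof of Theorem \ref{thm:main}. Otherwise $X_I=Y$, and $\Lambda$ is virtually contained in the kernel $N$ of the action on the product $X'$ of all symmetric factors.

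Paths in $\cC$ are uniform quasi-geodesics in $\Gamma$ \cite[Theorem 3.3.4]{ECH}, and hence in $Y$. All backward rays of $\omega$ fellow travel, so they converge to the same point $b\in\partial Y$. Given $g\in\Gamma$, translate the backward ray from $(gf,q)$ by $g^{-1}$. This gives a uniform quasi-geodesic in $\Theta\Lambda o$ from a point of $\Theta o$ to $g^{-1}b$.

The action of $\Gamma$ on $Y$ is cocompact and has no finite orbit in $\partial Y$, so $\Gamma b$ is dense in $\partial Y$. Every point of $Y$ is therefore uniformly close to a geodesic ray from $o$ to a point of $\Gamma b$. By the Morse lemma, $\Theta\Lambda o$ is coarsely dense in $Y$. Since $N$ is normal and virtually contains $\Lambda$, it acts cocompactly on $Y$.

Thus the elements of $\Gamma$ that move $o$ by at most a given amount in $X'$ lie in finitely many cosets of $N$. This says that the image of $\Gamma$ in $\Isom(X')$ is discrete.
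\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
An automatic uniform lattice $\Gamma\leq G\times\Aut(T)$ has a faithful standard action on the product $X$ of $T$ with the symmetric space of $G$. Write $X=X'\times X''$, with $X'$ as in Proposition \ref{prop:onegraph}, and let $N$ be the kernel of the action on $X'$. Since the image of $\Gamma$ in $\Isom(X')$ is discrete, $N$ acts geometrically on $X''$. In particular, it is infinite and finitely generated.

By Lemma \ref{lem:centraliser}, the centraliser $H$ of $N$ acts cocompactly on $X'$. So $H$ is infinite, and $HN$ acts cocompactly on $X$ and has finite index in $\Gamma$. An element of $H\cap N$ has bounded displacement on $X''$. It is therefore trivial on each symmetric factor and fixes every end of $T$. As $T$ is leafless, the element is trivial. Hence $HN\cong H\times N$.
\end{proof}

\subsection{Groups quasi-isometric to products of hyperbolic spaces}\label{sec:class}
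\begin{proof}[Proof of Theorem \ref{thm:A}]
By \cite[Theorem 6.1]{Mar} and its proof, the quasi-action of $\Gamma$ on $\prod X_i$ is quasi-conjugate, factor by factor, to a geometric action on $\prod Y_i$ preserving the product structure. Each $Y_i$ is a rank one symmetric space or a locally finite hyperbolic graph. Let $\Gamma^*$ be a finite index subgroup whose action is standard.

Suppose $\Gamma^*$ has discrete image in $\Isom(Y_i)$ for every symmetric $Y_i$. Then so does $\Gamma_i$, and its action on $Y_i$ is quasi-conjugate to its action on a Cayley graph of this image. Thus (3) holds. With Theorem \ref{thm:biaut}, this proves $(1)\Rightarrow(3)$.

If (3) holds, then by \cite[\S2.3]{Mar} we may take every $Y_i$ to be a graph. Replacing each $Y_i$ by its Helly hull and taking the strong product gives a Helly graph on which $\Gamma$ acts geometrically \cite[\S6.3]{Mar}. This proves (2). Helly groups are biautomatic \cite[Theorem 1.5]{CCGHO}, and biautomatic groups are automatic.

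It remains to prove $(4)\Rightarrow(3)$ when $n=2$. If both $Y_i$ are graphs, there is nothing to prove. If exactly one is a graph, Proposition \ref{prop:onegraph} shows that the image of $\Gamma^*$ in the other factor is discrete. If both are symmetric, the group $\Lambda$ of Theorem \ref{thm:main} has infinite image in at least one of them, so one projection of $\Gamma^*$ is discrete. The other is then discrete by \cite[Proposition 6.9]{Mar}. In every case (3) holds.
\end{proof}

\end{document}
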